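\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\<{\langle}
\def\>{\rangle}
\def\d{{\rm d}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\eps{\varepsilon}

\begin{document}

\title{The SQG equation with transport noise and white noise data:\\ uniqueness in law and convergence of point vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the inviscid Surface Quasi-Geostrophic (SQG) equation on $\T^2$, started from white noise and perturbed by a transport noise with square summable coefficients $\theta_k$. The nonlinear term has infinite variance, and the equation is scaling supercritical for every such noise. We prove that it nevertheless has an energy solution, unique in law, provided that $\sum_k\theta_k^2\log|k|=\infty$ and $\theta$ satisfies a mild regularity condition. The noise may be arbitrarily weak. The solution is an exponentially mixing Markov process, and it is the limit of the stochastic SQG point vortex system in the central limit scaling. Analogous results hold for the modified SQG and 2D Euler equations.
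\end{abstract}

\section{Introduction}

On the torus $\T^2=\R^2/\Z^2$ and for $\eps\in[0,1]$, consider
\begin{equation}\label{eq}
\left\{\aligned
&\d\xi+u\cdot\nabla\xi\,\d t+\sum_{k\in\Z^2_0}\theta_k\,\sigma_k\cdot\nabla\xi\circ\d W^k_t=0,\\
&u=\nabla^\perp(-\Delta)^{-(1+\eps)/2}\xi=K_\eps*\xi .
\endaligned\right.
\end{equation}
Here $\Z^2_0=\Z^2\setminus\{0\}$, the $\sigma_k$ form the real Fourier basis of divergence free vector fields with zero mean, and the $W^k$ are independent Brownian motions. The nonzero real sequence $\theta\in\ell^2(\Z^2_0)$ depends only on $|k|$. The values $\eps=0$ and $\eps=1$ give the SQG and the Euler equation, and the intermediate ones the modified SQG (mSQG) equations.

The law $\mu$ of white noise with zero spatial mean lives on $H^{-1-}=\cap_{s<-1}H^s(\T^2)$ and is formally invariant for \eqref{eq}. Tested against a function $\phi$, the nonlinear term becomes $\<\xi\otimes\xi,H^\phi\>$, where
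\begin{equation}\label{H}
H^\phi(x,y)=\tfrac12K_\eps(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y)).
\end{equation}
This kernel has a singularity of order $|x-y|^{\eps-1}$. It therefore defines an element of $L^2(\mu)$ when $\eps>0$, but not when $\eps=0$.

Without noise, solutions with marginal law $\mu$ were constructed in \cite{AC,F} for $\eps=1$ and in \cite{FS} for $0<\eps<1$. Flandoli and Luo \cite{FL1,FL2} added transport noise to the Euler equation, obtained a gradient estimate for the Kolmogorov equation, and raised the question of uniqueness. Luo and Zhu \cite{LZ} proved existence for \eqref{eq} when $\eps>0$. Extending \cite{FL3}, they also showed that a high frequency limit of the noise produces a viscous equation, for which they proved uniqueness in law. Two problems are left open in \cite{LZ}: uniqueness for the inviscid equation \eqref{eq} itself, and the meaning of the equation at $\eps=0$. We show that a sufficiently rough noise settles both.

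We assume throughout that there are $a\in(0,1)$ and $c>0$ such that
\begin{equation}\label{reg}
|\theta_l|\ge c\,\big(|k|/|l|\big)^{1+a}|\theta_k|\qquad\text{whenever }|l|\ge|k|.
\end{equation}
Our condition for uniqueness is
\begin{equation}\label{osgood}
\sum_k\theta_k^2\,\ell_\eps(|k|)=\infty,\qquad
\ell_\eps(r)=\begin{cases}\log(1+r),&\eps=0,\\ r^\eps,&0<\eps<1,\\ r/\sqrt{\log(1+r)},&\eps=1.\end{cases}
\end{equation}
For the SQG equation, both conditions hold if
$$\theta_k=\frac{\kappa\,{\bf 1}_{\{|k|\ge k_0\}}}{|k|\,\log^{b}(1+|k|)},\qquad \frac12<b\le1,$$
however small $\kappa>0$ and however large $k_0$ are. For $\eps>0$ they hold for the Kraichnan spectra $\theta_k=|k|^{-1-\alpha}$ with $0<\alpha\le\eps/2$, and also for $\theta_k=|k|^{-1-\eps/2}\log^{-1/4}(1+|k|)$.

We work with energy solutions in the spirit of \cite{GoJ,GJ}. These are weak solutions with marginal law $\mu$ for which the ``It\^o trick'' holds; see Definition \ref{def}.

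\begin{theorem}[Well-posedness]\label{thm-main}
Let $\eps\in[0,1]$ and assume \eqref{reg} and \eqref{osgood}. Then \eqref{eq} has an energy solution $\xi$, and its law on $C(\R_+,H^{-1-})$ is unique. The process $\xi$ is stationary and Markov, and for some $c_0>0$ its semigroup satisfies
$$\|T_tF-\mu(F)\|_{L^2(\mu)}\le e^{-c_0t}\|F\|_{L^2(\mu)},\qquad F\in L^2(\mu),\ t\ge0.$$
\end{theorem}

Next, let the $\gamma_i$ be i.i.d., centred, with unit variance and finite moments of all orders. Let the $X^i_0$ be i.i.d. and uniform on $\T^2$, with $\gamma$, $X_0$ and $W$ independent. For $1\le i\le N$ consider
\begin{equation}\label{pv}
\d X^i_t=\frac1{\sqrt N}\sum_{j\ne i}\gamma_jK_\eps(X^i_t-X^j_t)\,\d t+\sum_{|k|\le M_N}\theta_k\sigma_k(X^i_t)\circ\d W^k_t,
\end{equation}
and put $\xi^N_t=N^{-1/2}\sum_i\gamma_i(\delta_{X^i_t}-1)$. We take any $M_N\to\infty$ if $\eps>0$, and $M_N\ge N^5$ if $\eps=0$. The kernel is not regularized.

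\begin{theorem}[Convergence of point vortices]\label{thm-pv}
Under the same assumptions, $\xi^N$ converges in law to the energy solution of \eqref{eq}. More precisely, every finite family of Fourier coefficients converges in law for the topology of locally uniform convergence in time.
\end{theorem}

For $\eps>0$, Gaussian intensities and $M_N=N$, this is the approximation used in \cite{LZ}, up to the normalization of $\theta$. The solutions obtained there along subsequences therefore all have the same law. They also have a limit at the SQG endpoint.

\begin{corollary}\label{cor}
Assume \eqref{reg} and $\sum_k\theta_k^2\log|k|=\infty$. As $\eps\downarrow0$, the energy solutions of \eqref{eq} converge in law in $C(\R_+,H^{-1-})$ to the one for $\eps=0$.
\end{corollary}

To see the difficulty, put $\nu(R)=\sum_{|k|\ge R}\theta_k^2$. The zoom $\xi\mapsto R^{-1}\xi(R^{\eps-2}t,x/R)$ preserves white noise and the deterministic equation. Under the rescaled noise, the relative diffusivity of two points at unit distance is $O(R^\eps\nu(R))$. For $\eps=0$ this tends to zero for \emph{every} $\theta\in\ell^2$. So the nonlinearity dominates the noise at small scales and cannot be treated as a perturbation.

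For dissipative equations with additive noise, uniqueness of energy solutions was proved in subcritical cases by Gubinelli and Perkowski \cite{GP}. Critical cases, including viscous SQG, were treated by Gr\"afner and Perkowski; see \cite{GPP} and the references there, and \cite{GrP} for supercritical SDEs. Regularization by Kraichnan noise is known for Euler and mSQG equations with function-valued data \cite{CM,BGM,BG,LT}, a class far smoother than white noise. Condition \eqref{osgood} is analogous to the conditions of Tao \cite{T} and of Barbato, Morandin and Romito \cite{BMR} for slightly supercritical Navier--Stokes equations.

Our proof uses a Littlewood--Paley decomposition of $L^2(\mu)$ with respect to a single operator $\cK$, the second quantization of the Laplacian, which controls frequency and chaos order together. There are two main estimates.

The first, Proposition \ref{prop-coercive}, bounds the Dirichlet form of the noise from below by $\cK\,\nu(\cK^{1/2})$. It is an anomalous regularization inequality for the $n$-point motion, uniform in $n$; for estimates on two-point functions see \cite{GGM,R,LT}. It is obtained by using the scaling limit mechanism of \cite{FL3} at all scales at once.

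The second, Proposition \ref{prop-flux}, bounds the flux of the $L^2(\mu)$ norm through the level $\cK=4^J$, in the manner of the energy flux estimate of \cite{CCFS}. Under \eqref{osgood}, a flux that stays away from zero would force infinite dissipation. This gives an energy identity for the Kolmogorov equation, and hence uniqueness.

We do not know whether \eqref{osgood} is necessary. We make no claim about pathwise uniqueness, nor about the equation without noise.

Section \ref{sec-exist} defines the nonlinear term and constructs solutions from point vortices. Section \ref{sec-form} studies the Dirichlet form. Section \ref{sec-unique} proves uniqueness and completes the proofs of the results above. Two Fourier computations are postponed to the appendix.

\section{Existence of white noise solutions to \eqref{eq}}\label{sec-exist}

Condition \eqref{osgood} is not used in this section or the next. Implicit constants may depend on $\theta$.

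\subsection{Preliminaries}

Write $\Z^2_0=\Z^2_+\sqcup(-\Z^2_+)$, $e_k(x)=e^{2\pi{\rm i}k\cdot x}$ and $v_k=k^\perp/|k|$. We take $\sigma_k=\sqrt2\,v_k\cos(2\pi k\cdot x)$ for $k\in\Z^2_+$, and $\sigma_k=\sqrt2\,v_k\sin(2\pi k\cdot x)$ otherwise. Then $\sigma_k\cdot\nabla\sigma_k=0$, and for summable radial weights $c_k$,
\begin{equation}\label{cov}
\sum_kc_k\,\sigma_k(x)\otimes\sigma_k(y)=\sum_kc_k\,v_k\otimes v_k\,e_k(x-y),\qquad
\sum_kc_k\,v_k\otimes v_k=\frac12\Big(\sum_kc_k\Big)I_2 .
\end{equation}

Averaging the square of \eqref{reg} over $R'\le|l|<2R'$ gives $\theta_k^2\lesssim (R')^{2a}|k|^{-2-2a}\nu(R')$ for $|k|\le R'$. Consequently, for $1\le R\le R'$,
\begin{equation}\label{tail}
|k|^2\theta_k^2\lesssim\nu(|k|),\qquad \nu(R)\lesssim(R'/R)^{2a}\nu(R'),\qquad \sum_{|k|<R}|k|^2\theta_k^2\lesssim R^2\nu(R).
\end{equation}
We write $\nu_j=\nu(2^j)$. Since $\theta\ne0$, we have $\nu_j\gtrsim4^{-aj}$, and $\theta_k^2\gtrsim|k|^{-2-2a}$ for large $|k|$.

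Test functions $\phi$ are real trigonometric polynomials with zero mean. Let $\cP$ be the space of functions $F(\xi)=f(\<\xi,\phi_1\>,\dots,\<\xi,\phi_d\>)$ with $f$ a polynomial. Put
$$DF=\sum_i\partial_if\,\phi_i,\qquad L_kF=\<\xi,\sigma_k\cdot\nabla DF\>.$$
The operator $L_k$ maps $\cP$ to itself and is skew-symmetric in $L^2(\mu)$. In the Wiener chaos expansion $F=\sum_nW_n(F_n)$, it acts on the kernel $F_n$ as $\sum_{i\le n}\sigma_k(x_i)\cdot\nabla_{x_i}$. Let $\cK$ act on $F_n$ as $-(4\pi^2)^{-1}\Delta$, that is, as the Fourier multiplier $|p_1|^2+\dots+|p_n|^2$, and set
$$P_j={\bf 1}_{\{4^j\le\cK<4^{j+1}\}},\qquad j\ge0.$$
All the $p_i$ are nonzero. So the kernel of $\cK$ in $L^2(\mu)$ consists of the constants, and the range of $P_j$ is a finite dimensional subspace of $\cP$.

We also write $L_k,\cK,P_j$ for the corresponding operators on functions on $(\T^2)^n$. The symbol $\|\cdot\|$ denotes the $L^2$ norm on either space, and $\|\cdot\|_p$ the $L^p$ norm of a random variable.

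The next lemma says that high modes of the noise act on low frequencies like a Laplacian, with an error that does not grow with $n$. It is proved in the appendix.

\begin{lemma}\label{lem-high}
Let $R\ge1$ and $r\ge4R$. Let $c_k\ge0$ be radial weights supported in $\{r\le|k|<2r\}$, with sum $w$, and put
$$\mathcal T=\sum_kc_kL_k^2+2\pi^2w\,\cK .$$
Let $G={\bf 1}_{\{\cK\le R^2\}}G$ belong to $L^2((\T^2)^n)$ or to $L^2(\mu)$. Then $\mathcal TG={\bf 1}_{\{r^2\le\cK<16r^2\}}\mathcal TG$, and
$$\|\mathcal TG\|\le CR\,\|c\|_{\ell^2}\|\cK G\|,\qquad \sum_kc_k\|L_kG\|^2=2\pi^2w\|\cK^{1/2}G\|^2,$$
where $C$ is an absolute constant.
\end{lemma}

\subsection{Definition of the nonlinear term}

The kernel $H^\phi$ is integrable for all $\eps\in[0,1]$. Its Fourier coefficients are $V(p,q)\hat\phi(p+q)$, where
$$V(p,q)=\tfrac12(2\pi)^{1-\eps}(p^\perp\cdot q)\big(|p|^{-1-\eps}-|q|^{-1-\eps}\big),$$
with $V=0$ if $p=0$ or $q=0$. For $0<|p|\le|q|$ we have $|p^\perp\cdot q|\le|p||p+q|$ and $1-(|p|/|q|)^{1+\eps}\le2|p+q|/|q|$. Hence
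\begin{equation}\label{V}
|V(p,q)|\lesssim|p+q|^2\,|p|^{-\eps}|q|^{-1},\qquad 0<|p|\le|q|.
\end{equation}
For a given value of $p+q$, the $j$-th shell contains $O(4^j)$ pairs $(p,q)$. Thus, uniformly in $j$ and $\eps$,
\begin{equation}\label{shell}
\|P_jH^\phi\|\lesssim C_\phi:=\sum_l|l|^2|\hat\phi(l)|.
\end{equation}
Let $H^\phi_m$ be the part of $H^\phi$ with frequencies $|p|,|q|\le m$. Since $V(p,-p)=0$,
$$B^m(\xi,\phi):=\<\xi\otimes\xi,H^\phi_m\>=W_2(H^\phi_m).$$

The bound \eqref{shell} is not summable in $j$. We gain summability by writing each shell as a divergence along the noise, up to a small remainder. Put $\delta=(1-a)/(1+a)$.

\begin{lemma}\label{lem-div}
Let $h=P_jh$ be a symmetric function on $(\T^2)^2$ with zero mean in each variable. There are symmetric trigonometric polynomials $h_k$ and $g$, with zero mean in each variable, such that
$$h=\sum_{|k|\le C4^j}\theta_kL_kh_k+g,\qquad \Big(\sum_k\|h_k\|^2\Big)^{1/2}+\|g\|\lesssim2^{-\delta j}\|h\|.$$
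\end{lemma}

\begin{proof}
Take $R=2^{j+1}$ and $r=C_02^{2j/(1+a)}$, where $C_0\ge8$ is so large that $\theta_k^2\gtrsim|k|^{-2-2a}$ for $|k|\ge C_0$. Let $c$ be the uniform probability on $\{r\le|k|<2r\}$, and put $G=(2\pi^2\cK)^{-1}h$. Then
$$h=-\sum_kc_kL_k^2G+\mathcal TG.$$
Set $g=\mathcal TG$, and $h_k=-c_k\theta_k^{-1}L_kG$ on the support of $c$. Since $c_k\theta_k^{-2}\lesssim r^{2a}$ and $\|c\|_{\ell^2}\lesssim r^{-1}$, Lemma \ref{lem-high} gives
$$\sum_k\|h_k\|^2\lesssim r^{2a}4^{-j}\|h\|^2,\qquad\|g\|\lesssim2^jr^{-1}\|h\|.$$
Both $r^a2^{-j}$ and $2^jr^{-1}$ are of order $2^{-\delta j}$.
\end{proof}

We say that a continuous process $\xi$ with marginal law $\mu$ \emph{satisfies the It\^o trick} if, for every $p\ge2$, there is $C_p$ such that
\begin{equation}\label{ito}
\Big\|\int_s^t\sum_k\theta_kL_kF_k(\xi_r)\,\d r\Big\|_p\le C_p\sqrt{t-s}\,\Big\|\Big(\sum_kF_k^2\Big)^{1/2}\Big\|_{L^p(\mu)}
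\end{equation}
for all $s\le t$ and all finite families $F_k\in\cP$.

\begin{proposition}\label{prop-nonlin}
For such a process, $\int_s^tB^m(\xi_r,\phi)\,\d r$ converges in every $L^p$, $p<\infty$, to a limit $A_{s,t}(\phi)$. Uniformly in $m\ge0$ and $\eps\in[0,1]$,
\begin{equation}\label{rate}
\Big\|A_{s,t}(\phi)-\int_s^tB^m(\xi_r,\phi)\,\d r\Big\|_p\lesssim_pC_\phi(1+m)^{-\delta}\big(\sqrt{t-s}+t-s\big).
\end{equation}
\end{proposition}

\begin{proof}
For $m'>m$, the function $h=P_j(H^\phi_{m'}-H^\phi_m)$ vanishes if $2^{j+1}\le m$, and $\|h\|\lesssim C_\phi$ by \eqref{shell}. Lemma \ref{lem-div} gives $W_2(h)=\sum_k\theta_kL_kW_2(h_k)+W_2(g)$. Apply \eqref{ito} to the sum and Minkowski's inequality to the last term. Since $L^p$ norms are equivalent on the second chaos,
$$\Big\|\int_s^tW_2(h)(\xi_r)\,\d r\Big\|_p\lesssim_pC_\phi2^{-\delta j}\big(\sqrt{t-s}+t-s\big).$$
Now sum over $j$.
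\end{proof}

For $\eps>0$, the limit is simply the time integral of $\<\xi_r\otimes\xi_r,H^\phi\>$.

\begin{definition}\label{def}
An energy solution of \eqref{eq} is an adapted process $\xi$ with paths in $C(\R_+,H^{-1-})$, on a filtered space carrying independent $(\mathcal F_t)$-Brownian motions $W^k$, such that:
\begin{itemize}
\item[\rm(i)] $\xi_t$ has law $\mu$ for every $t$;
\item[\rm(ii)] $\xi$ satisfies the It\^o trick;
\item[\rm(iii)] for every test function $\phi$ and every $t$, almost surely,
$$\<\xi_t,\phi\>=\<\xi_0,\phi\>+A_{0,t}(\phi)+\frac{\|\theta\|_{\ell^2}^2}4\int_0^t\<\xi_s,\Delta\phi\>\,\d s+\sum_k\theta_k\int_0^t\<\xi_s,\sigma_k\cdot\nabla\phi\>\,\d W^k_s.$$
\end{itemize}
\end{definition}

\subsection{Stochastic point vortex systems}

The next proof combines the collision argument of \cite{DP} with the forward--backward martingale decomposition of \cite{LyZ}.

\begin{lemma}\label{lem-pv}
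Almost surely, \eqref{pv} has a global solution $X=(X^1,\dots,X^N)$ without collisions. The process $(\gamma,X_t)$ is stationary. For $p\ge2$ and functions $f_k(\gamma,x)$ that are smooth in $x$,
\begin{equation}\label{ito-pv}
\Big\|\sup_{t\le T}\Big|\int_0^t\sum_{|k|\le M_N}\theta_kL_kf_k(\gamma,X_s)\,\d s\Big|\,\Big\|_p\le C_p\sqrt T\,\Big\|\Big(\sum_kf_k(\gamma,X_0)^2\Big)^{1/2}\Big\|_p,
\end{equation}
where $C_p$ depends only on $p$.
\end{lemma}

\begin{proof}
We condition on $\gamma$. Near the origin, $K_\eps$ is the sum of $c_\eps x^\perp|x|^{\eps-3}$ and a smooth field. Let $\eta:\R_+\to[0,1]$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For small $\tau>0$ put
$$K^\tau(x)=K_\eps(x)-\eta(|x|/\tau)\,c_\eps x^\perp|x|^{\eps-3}.$$
This field is smooth and divergence free, and equals $K_\eps$ for $|x|\ge\tau$. Moreover $\|K^\tau\|_{L^1}\lesssim\log(1/\tau)$, and the radial component of $K^\tau$ near $0$ is bounded uniformly in $\tau$. Let $X^\tau$ solve \eqref{pv} with this kernel. Its stochastic flow preserves Lebesgue measure, so $X^\tau$ is stationary and $X^\tau_T$ is independent of $W$.

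Apply It\^o's formula to $\psi(x)=\eta(|x_1-x_2|/(2\tau))$, whose support has measure $O(\tau^2)$. Only the radial component of the interaction between the first two vortices acts on $\psi$. Therefore the derivative of $\psi$ along the drift has $L^1$ norm $O(\tau\log(1/\tau))$. The functions $L_k\psi$ and $L_k^2\psi$ are bounded uniformly in $\tau$, since $\sigma_k$ is smooth. Thus $\E\sup_{t\le T}\psi(X^\tau_t)\to0$ as $\tau\to0$. The same holds for every pair of vortices. So there are no collisions, and $X^\tau=X$ on $[0,T]$ with probability tending to one. In particular $X$ is stationary.

By Fatou's lemma, it suffices to prove \eqref{ito-pv} for $X^\tau$. The process $\hat X_t=X^\tau_{T-t}$ solves the Stratonovich equation with the opposite drift, driven by $\hat W_t=W_{T-t}-W_T$ (see \cite{Ku}), and $\hat X_0$ is independent of $\hat W$. Put
$$I_t=\sum_k\int_0^tf_k(X^\tau_s)\,\d W^k_s,\qquad\hat I_t=\sum_k\int_0^tf_k(\hat X_s)\,\d\hat W^k_s .$$
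The corresponding Stratonovich integrals, over $[0,t]$ and $[T-t,T]$ respectively, add up to zero. Their It\^o corrections are equal. Hence
$$\int_0^t\sum_k\theta_kL_kf_k(X^\tau_s)\,\d s=-I_t-(\hat I_T-\hat I_{T-t}).$$
The Burkholder--Davis--Gundy inequality and stationarity give the bound conditionally on $\gamma$. Finally we average its $p$-th power over $\gamma$.
\end{proof}

\subsection{Passage to the limit}

\begin{proposition}\label{prop-exist}
The Fourier coefficients of $\xi^N$ are tight in $C(\R_+)$, and every limit point of $(\xi^N,W)$ is an energy solution of \eqref{eq}.
\end{proposition}

\begin{proof}
For symmetric $h$, let $U_t(h)=N^{-1}\sum_{i\ne j}\gamma_i\gamma_jh(X^i_t,X^j_t)$. By stationarity,
\begin{equation}\label{U}
\E\,U_t(h)^2\le2\|h\|^2,\qquad\E|U_t(h)|\le N\|h\|_{L^1}.
\end{equation}
It\^o's formula, the oddness of $K_\eps$ and \eqref{cov} give
\begin{equation}\label{weak-pv}
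\d\<\xi^N_t,\phi\>=U_t(H^\phi)\,\d t+\frac14\sum_{|k|\le M_N}\theta_k^2\<\xi^N_t,\Delta\phi\>\,\d t+\sum_{|k|\le M_N}\theta_k\<\xi^N_t,\sigma_k\cdot\nabla\phi\>\,\d W^k_t.
\end{equation}

\emph{Step 1: replacement of the drift.} We claim that
\begin{equation}\label{replace}
\lim_{m\to\infty}\limsup_{N\to\infty}\E\sup_{t\le T}\Big|\int_0^t\big(U_s(H^\phi)-B^m(\xi^N_s,\phi)\big)\d s\Big|=0.
\end{equation}
The difference $B^m(\xi^N_s,\phi)-U_s(H^\phi_m)$ equals $N^{-1}\sum_i\gamma_i^2H^\phi_m(X^i_s,X^i_s)$. This is an average of centred i.i.d. variables, so it tends to zero in $L^2$. It remains to treat $U_s(h)$ with $h=H^\phi-H^\phi_m$. For $\eps>0$ we have $\|h\|\to0$ as $m\to\infty$, and \eqref{U} suffices.

Let $\eps=0$, and let $\tilde h$ be the Fej\'er mean of $h$ of order $N^2$. For fixed $m$ we have $|h|\lesssim|x-y|^{-1}$ and $|\nabla h|\lesssim|x-y|^{-2}$, whence $\|h(\cdot+z)-h\|_{L^1}\lesssim|z|^{3/4}$. It follows that $\|h-\tilde h\|_{L^1}\lesssim_mN^{-3/2}$, so $U_s(h-\tilde h)$ is negligible by \eqref{U}.

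The function $P_j\tilde h$ vanishes unless $m<2^{j+1}\lesssim N^2$, and its norm is $O(C_\phi)$. Decompose it by Lemma \ref{lem-div}. Only modes $|k|\lesssim N^4$ occur, and they satisfy $|k|\le M_N$ for large $N$. Since $U(L_kh_k)=L_kU(h_k)$, the estimates \eqref{ito-pv} and \eqref{U} give
$$\E\sup_{t\le T}\Big|\int_0^tU_s(\tilde h)\,\d s\Big|\lesssim_TC_\phi\sum_{2^{j+1}>m}2^{-\delta j}.$$
This proves \eqref{replace}.

\emph{Step 2: the limit.} The variables $\<\xi^N_t,\phi\>$ converge jointly, with all their moments, to those of white noise. For fixed $m$, replace $U_t(H^\phi)$ by $B^m(\xi^N_t,\phi)$ on the right-hand side of \eqref{weak-pv}. The resulting processes are tight by Kolmogorov's criterion. By \eqref{replace}, so are the processes $\<\xi^N,\phi\>$.

Let $(\xi,W)$ be a limit point. It satisfies (i), and the $W^k$ are Brownian motions for the filtration of $(\xi,W)$. Taking $f_k=F_k(\xi^N)$ in \eqref{ito-pv}, so that $L_kf_k=(L_kF_k)(\xi^N)$, we obtain (ii) in the limit. Each stochastic integral in \eqref{weak-pv} converges jointly with $(\xi^N,W)$, because its continuous integrand does; see \cite{KP}. The sum over $|k|\ge n$ has variance $O(\nu(n))$ uniformly in $N$. Together with \eqref{replace}, this gives (iii).

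Finally, (iii) and \eqref{rate} with $m=0$ show that, for $|t-s|\le1$,
\begin{equation}\label{holder}
\|\<\xi_t-\xi_s,e_l\>\|_p\lesssim_p\min\big\{1,|l|^2|t-s|^{1/2}\big\}.
\end{equation}
By interpolation and Kolmogorov's criterion with large $p$, the paths are continuous in $H^{-1-}$.
\end{proof}

\section{The Dirichlet form of the transport noise}\label{sec-form}

For $F\in L^2(\mu)$ define
$$\cE(F)=\sup\Big\{\Big\<F,\sum_k\theta_kL_kF_k\Big\>^2:\ \text{finite families }F_k\in\cP\text{ with }\sum_k\|F_k\|^2\le1\Big\}.$$
Suppose $\cE(F)<\infty$. By the Riesz theorem, for each $k$ with $\theta_k\ne0$ there is $L_kF\in L^2(\mu)$ such that $\<L_kF,G\>=-\<F,L_kG\>$ for all $G\in\cP$. Moreover $\cE(F)=\sum_k\theta_k^2\|L_kF\|^2$. We do not assume that $F$ can be approximated by polynomials in this norm.

\begin{proposition}\label{prop-coercive}
For every $F\in L^2(\mu)$,
\begin{equation}\label{coercive}
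\sum_{j\ge0}4^j\nu_j\|P_jF\|^2\lesssim\cE(F).
\end{equation}
In particular $\|F-\mu(F)\|\le\sum_j\|P_jF\|\lesssim\cE(F)^{1/2}$.
\end{proposition}

\begin{proof}
Assume $\cE(F)<\infty$. Fix an integer $n\ge3$, to be chosen below, and a truncation level $M>0$. Put
$$m_j=\min\{4^j\nu_{j+n},M\},\qquad t_j=\frac{m_j}{4^j\nu_{j+n}}\le1,\qquad x_j=\sqrt{m_j}\,\|P_jF\|.$$
Then $X^2:=\sum_jx_j^2$ is finite. By \eqref{tail}, $m_j\lesssim m_i$ for $j\le i$, uniformly in $n$ and $M$.

For $i\ge n$, let $\Lambda_i=\{2^i\le|k|<2^{i+1}\}$. Let $w_i$ and $\mathcal T_i$ be as in Lemma \ref{lem-high}, for the weights $c_k=\theta_k^2{\bf 1}_{\Lambda_i}(k)$. By \eqref{tail}, these weights satisfy $\|c\|_{\ell^2}\lesssim2^{-i}\nu_i$. We test the modes in $\Lambda_i$ against
$$G_i=\sum_{j\le i-n}t_jP_jF .$$
Since $\sum_{i\ge j+n}w_i=\nu_{j+n}$, Lemma \ref{lem-high} gives
$$\sum_i\sum_{k\in\Lambda_i}\theta_k^2\|L_kG_i\|^2=2\pi^2\sum_jt_j^2\nu_{j+n}\|\cK^{1/2}P_jF\|^2\lesssim X^2 .$$
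By the Cauchy--Schwarz inequality,
\begin{equation}\label{upper}
Y:=\sum_i\sum_{k\in\Lambda_i}\theta_k^2\<L_kF,L_kG_i\>\lesssim\cE(F)^{1/2}X.
\end{equation}

On the other hand,
$$Y=\sum_i\big(2\pi^2w_i\<F,\cK G_i\>-\<F,\mathcal T_iG_i\>\big)\ge2\pi^2X^2-\sum_{i\ge j+n}t_j|\<F,\mathcal T_iP_jF\>| .$$
Apply Lemma \ref{lem-high} to $P_jF$ with $R=2^{j+1}$. Using $\nu_i\le\nu_{j+n}$, we get
$$t_j|\<F,\mathcal T_iP_jF\>|\lesssim2^{j-i}m_j\|P_jF\|\big(\|P_iF\|+\|P_{i+1}F\|\big)\lesssim2^{j-i}x_j(x_i+x_{i+1}).$$
The sum of these terms over $i\ge j+n$ is at most $C2^{-n}X^2$, with $C$ independent of $n$ and $M$.

For large $n$ we therefore have $Y\ge X^2$, and \eqref{upper} gives $X^2\lesssim\cE(F)$. Let $M\to\infty$ and use $\nu_{j+n}\gtrsim_n\nu_j$ to obtain \eqref{coercive}. The last assertion follows from $4^j\nu_j\gtrsim4^{(1-a)j}$.
\end{proof}

We shall use the spectral cutoffs
$$\chi_J=\chi(4^{-J}\cK),\qquad\chi(t)=\min\{1,(2-t)_+\},$$
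which map $L^2(\mu)$ into $\cP$. To estimate their commutators, write $\xi=\sum_p\hat\xi_pe_p$ and $D_p=\partial/\partial\hat\xi_p$, acting on complex valued polynomials. Multiplication by $\hat\xi_p$ is the operator $D_p^*+D_{-p}$, and
\begin{equation}\label{ccr}
[D_p,D_q^*]=\delta_{p,q},\qquad\cK=\sum_p|p|^2D_p^*D_p,\qquad D_pf(\cK)=f(\cK+|p|^2)D_p .
\end{equation}

The next result plays the role of the DiPerna--Lions commutator lemma \cite{DL}.

\begin{proposition}\label{prop-comm}
If $\cE(F)<\infty$, then $\sum_k\theta_k^2\<L_kF,L_k\chi_JF\>\to\cE(F)$ as $J\to\infty$.
\end{proposition}

\begin{proof}
Put $R=2^J$ and $Q={\bf 1}_{\{\cK\le100R^2\}}$. By \eqref{coercive} and dominated convergence,
$$r_J^2:=\nu(8R)\|\cK^{1/2}QF\|^2\lesssim\sum_{j\le J+3}\frac{\nu_{J+3}}{\nu_j}\,4^j\nu_j\|P_jF\|^2\longrightarrow0 .$$
For the high modes, Lemma \ref{lem-high} gives $\sum_{|k|\ge8R}\theta_k^2\|L_k\chi_JF\|^2\lesssim r_J^2$.

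Now let $|k|<8R$. The operator $L_k$ is a linear combination, with bounded coefficients, of the two operators $\sum_p(v_k\cdot p)D^*_{p\pm k}D_p$. It changes $\cK^{1/2}$ by at most $|k|$, so
$$L_k\chi_JF-\chi_JL_kF=Q[L_k,\chi_J]QF.$$
Let $q=p\pm k$ and $G,G'\in\cP$. By \eqref{ccr} and the Lipschitz bound on $\chi$,
$$|\<G',[D_q^*D_p,\chi_J]G\>|\le R^{-2}|k|(|p|+|q|)\,\|D_qG'\|\|D_pG\|.$$
Also $|v_k\cdot p|=|v_k\cdot q|\le\min\{|p|,|q|\}$. Summing over $p$, we find
$$|\<G',[L_k,\chi_J]G\>|\lesssim R^{-2}|k|\,\|\cK^{1/2}G'\|\|\cK^{1/2}G\|.$$
Hence $\|Q[L_k,\chi_J]QF\|\lesssim R^{-1}|k|\,\|\cK^{1/2}QF\|$, and the last bound in \eqref{tail} gives
$$\sum_{|k|<8R}\theta_k^2\|L_k\chi_JF-\chi_JL_kF\|^2\lesssim r_J^2 .$$

The sum in the statement is therefore $\sum_{|k|<8R}\theta_k^2\<L_kF,\chi_JL_kF\>+O(\cE(F)^{1/2}r_J)$, which converges to $\cE(F)$.
\end{proof}

\section{Uniqueness in law for \eqref{eq}}\label{sec-unique}

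From now on, constants may also depend on $\eps$. For $F\in\cP$ put
$$\cS F=\frac12\sum_k\theta_k^2L_k^2F,\qquad\cG^mF=B^m(\xi,DF).$$
The first series converges in $L^2(\mu)$, since $\sigma_k\cdot\nabla\sigma_k=0$ implies $\sup_k\|L_k^2F\|<\infty$.

\subsection{The flux estimate}

Consider the formal series
$$\cG_+=\sum_{p,q}V(p,q)D_p^*D_q^*D_{p+q},$$
and let $\cG^m_+$ be its part with $|p|,|q|,|p+q|\le m$. For $F\in\cP$, both $P_i\cG_+F$ and $\cG_+^*F$ are finite sums. Put $b_i=2^{-\eps i}$ if $\eps<1$, and $b_i=2^{-i}\sqrt{i+1}$ if $\eps=1$. The following lemma is proved in the appendix. Its bounds contain no factor depending on the chaos order.

\begin{lemma}\label{lem-drift}
For $F\in\cP$ and all large $m$, we have $\cG^mF=\cG^m_+F-\cG_+^*F$. Moreover, if $F=P_jF$ and $F'=P_iF'$, then
\begin{align}
|\<F',\cG_+F\>|&\lesssim b_i4^j\|F\|\|F'\|\qquad\text{when }i\ge j+4,\label{far}\\
|\<F',[\cG_+,\chi_J]F\>|&\lesssim{\bf 1}_{\{j\le J+1,\ i\ge J-1\}}\,b_i4^j\|F\|\|F'\|.\label{near}
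\end{align}
\end{lemma}

Let $\cE(\rho)<\infty$ and $F\in\cP$. By \eqref{far}, $\sup_i\|P_i\cG_+F\|<\infty$. By Proposition \ref{prop-coercive}, $\sum_i\|P_i\rho\|<\infty$. For large $m$, the function $P_i\cG_+^mF$ is an orthogonal projection of $P_i\cG_+F$, and the two agree when $2^{i+1}\le m$. So we may define
\begin{equation}\label{pair}
\<\rho,\cG F\>:=\lim_{m\to\infty}\<\rho,\cG^mF\>=\sum_i\<P_i\rho,\cG_+F\>-\<\rho,\cG_+^*F\>.
\end{equation}

\begin{proposition}\label{prop-flux}
If $\cE(\rho)<\infty$, then
$$\sum_{J\ge0}\frac{\nu_J}{b_J}\,|\<\rho,\cG\chi_J\rho\>|\lesssim\cE(\rho).$$
In particular, \eqref{osgood} implies $\liminf_{J\to\infty}|\<\rho,\cG\chi_J\rho\>|=0$.
\end{proposition}

\begin{proof}
Put $y_j=2^j\sqrt{\nu_j}\,\|P_j\rho\|$, so that $\sum_jy_j^2\lesssim\cE(\rho)$. By \eqref{pair} and \eqref{near},
$$|\<\rho,\cG\chi_J\rho\>|=\Big|\sum_{i,j}\<P_i\rho,[\cG_+,\chi_J]P_j\rho\>\Big|\lesssim\sum_{j\le J+1,\ i\ge J-1}\frac{b_i\,2^{j-i}}{\sqrt{\nu_i\nu_j}}\,y_iy_j .$$
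In this range $b_i\lesssim b_J$, and \eqref{tail} gives $\nu_j\gtrsim\nu_J$ and $\nu_i\gtrsim4^{-a(i-J)}\nu_J$. Therefore
$$\frac{\nu_J}{b_J}|\<\rho,\cG\chi_J\rho\>|\lesssim\Big(\sum_j2^{-(1-a)|j-J|}y_j\Big)^2,$$
and Young's convolution inequality proves the first claim. For the second, note that
$$\sum_J\frac{\nu_J}{b_J}=\sum_k\theta_k^2\sum_{2^J\le|k|}\frac1{b_J}\gtrsim\sum_k\theta_k^2\,\ell_\eps(|k|).\qedhere$$
\end{proof}

\subsection{The Kolmogorov equation}

\begin{proposition}\label{prop-res}
Assume \eqref{osgood}. Let $\lambda>0$ and $g,\rho\in L^2(\mu)$. Suppose that $\cE(\rho)<\infty$ and
\begin{equation}\label{res}
\lambda\<\rho,F\>-\<\rho,\cS F\>-\<\rho,\cG F\>=\<g,F\>\qquad\text{for all }F\in\cP.
\end{equation}
Then
\begin{equation}\label{energy}
\lambda\|\rho\|^2+\tfrac12\cE(\rho)=\<g,\rho\>.
\end{equation}
In particular, \eqref{res} has at most one solution with $\cE(\rho)<\infty$.
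\end{proposition}

\begin{proof}
Take $F=\chi_J\rho$. By Proposition \ref{prop-comm}, $-\<\rho,\cS\chi_J\rho\>\to\frac12\cE(\rho)$. By Proposition \ref{prop-flux}, $\<\rho,\cG\chi_J\rho\>\to0$ along a subsequence. This gives \eqref{energy}. For uniqueness, apply it to the difference of two solutions.
\end{proof}

To connect \eqref{res} with energy solutions we need an It\^o formula. For $\eps=0$ this requires an argument, since $A_{0,t}(\phi)$ is not known to have finite variation.

\begin{lemma}\label{lem-ito}
Let $\xi$ be an energy solution and $F\in\cP$. There are a martingale $M^F$ and a constant $C$ such that, for $m\ge2$ and $t\ge0$,
$$\Big\|F(\xi_t)-F(\xi_0)-\int_0^t(\cS+\cG^m)F(\xi_s)\,\d s-M^F_t\Big\|_1\le C(1+t)^Cm^{-\delta}\sqrt{\log m}.$$
\end{lemma}

\begin{proof}
Write $F(\xi_t)=f(Y_t)$ with $Y^i_t=\<\xi_t,\phi_i\>$. Let $M$ be the vector of stochastic integrals in Definition \ref{def}(iii). Define the semimartingale $Y^{(m)}$ by the right-hand side of that equation, with $A_{0,t}(\phi_i)$ replaced by $\int_0^tB^m(\xi_s,\phi_i)\,\d s$. By \eqref{rate} and \eqref{shell}, for every $p<\infty$,
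$$\|Y_t-Y^{(m)}_t\|_p\lesssim(1+t)m^{-\delta},\qquad\|B^m(\xi_t,\phi_i)\|_p\lesssim\sqrt{\log m}.$$
The other drift term and the density of the bracket of $M$ have moments of all orders, bounded uniformly in time.

Apply It\^o's formula to $f(Y^{(m)})$, and then replace $Y^{(m)}$ by $Y$ in the arguments of the polynomials $f$, $\nabla f$ and $\nabla^2f$. H\"older's inequality and the It\^o isometry bound the error as stated, with $M^F=\int\nabla f(Y)\cdot\d M$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Existence is Proposition \ref{prop-exist}. Let $\xi$ be any energy solution, let $s\ge0$, and let $Z$ be bounded and $\mathcal F_s$-measurable. For $t\ge0$ define $\rho_t\in L^\infty(\mu)$ by
$$\<\rho_t,F\>=\E[ZF(\xi_{s+t})].$$
The map $t\mapsto\rho_t$ is weakly continuous in $L^2(\mu)$, and $\|\rho_t\|\le\|Z\|_2$. For $\lambda>0$ put $\rho^\lambda=\int_0^\infty e^{-\lambda t}\rho_t\,\d t$. Then, for $G\in\cP$,
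$$\<\rho^\lambda,G\>=\lambda\int_0^\infty e^{-\lambda t}\,\E\Big[Z\int_s^{s+t}G(\xi_r)\,\d r\Big]\d t .$$
Taking $G=\sum_k\theta_kL_kF_k$ and using \eqref{ito} with $p=2$ shows that $\cE(\rho^\lambda)<\infty$.

Since $\E[Z(M^F_{s+t}-M^F_s)]=0$, Lemma \ref{lem-ito} gives
$$\Big|\<\rho_t,F\>-\<\rho_0,F\>-\int_0^t\<\rho_r,(\cS+\cG^m)F\>\,\d r\Big|\lesssim(1+s+t)^Cm^{-\delta}\sqrt{\log m}.$$
Integrate against $\lambda e^{-\lambda t}\,\d t$ and let $m\to\infty$. By \eqref{pair}, $\rho^\lambda$ solves \eqref{res} with $g=\rho_0$.

By Proposition \ref{prop-res} and uniqueness of Laplace transforms, $\rho_t$ is determined by $\rho_0$. We write $\rho_t=T_t^*\rho_0$. The linear map $T_t^*$ depends neither on $s$ nor on the solution. It is defined on all bounded $g$, as one sees by taking $Z=g(\xi_s)$, and it extends to a contraction of $L^2(\mu)$.

Let $T_t$ be its adjoint. Then $\E[ZF(\xi_{s+t})]=\<\rho_0,T_tF\>=\E[Z\,T_tF(\xi_s)]$, that is,
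$$\E[F(\xi_{s+t})\,|\,\mathcal F_s]=T_tF(\xi_s).$$
Every energy solution is thus a stationary Markov process with initial law $\mu$ and the same semigroup $T_t$. Its law is therefore unique.

The semigroup $T_t^*$ is weakly continuous, hence strongly continuous. By \eqref{energy} and Proposition \ref{prop-coercive}, its resolvent on functions of zero mean has norm at most $(\lambda+c_0)^{-1}$, for some $c_0>0$ and all $\lambda>0$. The exponential formula for semigroups now gives $\|T_t^*\|\le e^{-c_0t}$ on that subspace, and the same bound holds for $T_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-pv}]
By Proposition \ref{prop-exist}, the sequence is tight and its limit points are energy solutions. By Theorem \ref{thm-main}, they all have the same law.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The hypothesis implies \eqref{osgood} for every $\eps\in[0,1]$. Being limits of point vortices, the solutions satisfy \eqref{ito} with constants independent of $\eps$. Hence \eqref{rate} and \eqref{holder} are uniform in $\eps$, and the solutions are tight in $C(\R_+,H^{-1-})$. For fixed $m$, the coefficients of the polynomial $B^m(\cdot,\phi)$ are continuous in $\eps$. As in Step 2 of Proposition \ref{prop-exist}, with \eqref{rate} in place of \eqref{replace}, every limit point as $\eps\downarrow0$ is an energy solution for $\eps=0$. Theorem \ref{thm-main} identifies its law.
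\end{proof}

\section{Appendix: proofs of Lemmas \ref{lem-high} and \ref{lem-drift}}

\begin{proof}[Proof of Lemma \ref{lem-high}]
All the operators involved preserve each chaos, so it suffices to work on $(\T^2)^n$. By \eqref{cov}, the terms of $\sum_kc_kL_k^2$ in which both derivatives act on the same variable add up to $\frac w2\Delta=-2\pi^2w\cK$. Thus $\mathcal TG=2\sum_{i<j}\mathcal T_{ij}G$, where
$$\mathcal T_{ij}G=\sum_kc_k\,e_k(x_i-x_j)(v_k\cdot\nabla_{x_i})(v_k\cdot\nabla_{x_j})G.$$

A frequency $p\in(\Z^2)^n$ of $\mathcal T_{ij}G$ arises from a frequency $q$ of $G$, with $|q|\le R$, by adding $k$ to $q_i$ and $-k$ to $q_j$. Hence
$$r\le\sqrt2\,r-R\le|p|\le2\sqrt2\,r+R<4r,$$
which is the assertion on the support. Moreover, $p_i$ and $p_j$ are exactly the components of $p$ of length greater than $R$. So the functions $\mathcal T_{ij}G$ are mutually orthogonal.

For fixed $p$, only the $O(R^2)$ values of $k$ with $|p_i-k|\le R$ contribute. The Cauchy--Schwarz inequality gives
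$$\|\mathcal T_{ij}G\|^2\le CR^2\|c\|_{\ell^2}^2\sum_q|q_i|^2|q_j|^2|\hat G(q)|^2.$$
Summing over $i<j$ and using $\sum_{i<j}|q_i|^2|q_j|^2\le|q|^4$ proves the bound on $\mathcal TG$. Finally, $G$ and $\mathcal TG$ have disjoint spectral supports. So $\<G,\mathcal TG\>=0$, which is the last identity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-drift}]
The decomposition of $\cG^m$ is that of \cite{GP,LZ}; we check it for completeness. The function $V$ is real, symmetric and even, and
$$V(p,q)+V(q,r)+V(r,p)=0\qquad\text{if }p+q+r=0.$$
If $F$ depends only on modes of length at most $m$, then
$$\cG^mF=\sum V(p,q)(D_p^*+D_{-p})(D_q^*+D_{-q})D_{-r}F,$$
summed over $p+q+r=0$ with $0<|p|,|q|,|r|\le m$. The terms with two adjoints give $\cG_+^mF$. The terms with none vanish on symmetrization. The terms with one give
$$\sum\big(V(p,q)+V(p,r)\big)D_p^*D_{-q}D_{-r}F=-(\cG^m_+)^*F,$$
which equals $-\cG_+^*F$ for large $m$.

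Now let $F=P_jF$ and $F'=P_iF'$. By \eqref{ccr}, both quantities to be estimated have the form
$$I=\sum_{p,q}V(p,q)\<D_pD_qF',M_{p,q}D_{p+q}F\>.$$
Here $M_{p,q}=1$ for \eqref{far}, while for \eqref{near}
$$M_{p,q}=\chi\big(4^{-J}(\cK+|p+q|^2)\big)-\chi\big(4^{-J}(\cK+|p|^2+|q|^2)\big).$$
In the second case $\|M_{p,q}\|\le\min\{1,2\cdot4^{-J}|p||q|\}$. From \eqref{ccr} we also have
$$\sum_{p,q}|p|^2|q|^2\|D_pD_qF'\|^2\le\|\cK F'\|^2,\qquad\sum_k|k|^2\|D_kF\|^2=\|\cK^{1/2}F\|^2 .$$
The Cauchy--Schwarz inequality then gives
\begin{equation}\label{CS}
|I|\lesssim4^i2^j\,\Sigma^{1/2}\|F\|\|F'\|,\qquad\Sigma=\sup_k\sum_{p+q=k}\frac{V(p,q)^2\|M_{p,q}\|^2}{|k|^2|p|^2|q|^2},
\end{equation}
where the sum is restricted to pairs that contribute to $I$. By symmetry we may assume $|p|\le|q|$.

A pair contributes only if, for some eigenvalue $\kappa\ge0$ of $\cK$,
$$4^j\le\kappa+|k|^2<4^{j+1},\qquad4^i\le\kappa+|p|^2+|q|^2<4^{i+1}.$$
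Since $|k|^2\le2(|p|^2+|q|^2)$, this forces $j\le i+1$. The commutator also vanishes if $i,j\le J-1$, where $\chi_J=1$, and if $i,j\ge J+1$, where $\chi_J=0$. This accounts for the indicator in \eqref{near}.

Suppose first that $i\ge j+4$. Then $|k|<2^{j+1}$ and $2^{i-1}\le|p|\le|q|<2^{i+1}$. There are $O(4^i)$ such pairs for each $k$. By \eqref{V} and $\|M_{p,q}\|\le1$,
$$\Sigma\lesssim4^j\,2^{-2\eps i}\,16^{-i}.$$
Inserting this in \eqref{CS} proves \eqref{far}, and also \eqref{near} in this range.

It remains to prove \eqref{near} for $j-1\le i\le j+3$. Here we may assume $|i-J|\le3$ and $|j-J|\le3$, since otherwise the commutator vanishes. As $|k|\le2|q|$, the bound \eqref{V} gives $V(p,q)^2\lesssim|k|^2|p|^{-2\eps}$. Using $\|M_{p,q}\|\lesssim4^{-J}|p||q|$, we obtain
$$\Sigma\lesssim16^{-J}\sum_{0<|p|<2^{i+1}}|p|^{-2\eps}\lesssim16^{-J}4^ib_i^2 .$$
Then \eqref{CS} gives $|I|\lesssim b_i4^j\|F\|\|F'\|$.
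\end{proof}

\end{document}
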